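\documentclass[a4paper]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{convention*}{Convention}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\HH{\mathbb{H}}
\def\h{\mathfrak{h}}
\def\cut{\mathfrak{S}}
\def\Y{\mathcal{Y}}
\def\cZ{\mathcal{Z}}
\def\cS{\mathcal{S}}
\def\vol{\operatorname{vol}}
\def\defect{\operatorname{def}}

\title[Almost isometric maps and the simplicial volume]{On almost isometric maps from finite covers of hyperbolic 3-manifolds and the simplicial volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

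\begin{document}

\begin{abstract}
We prove that, given two closed hyperbolic 3-manifolds, some finite cover of the first maps to the second by a map which is almost a local isometry on almost all of its volume. It follows that the Gromov--Thurston inequality for mapping degrees is asymptotically sharp on the finite covers of every closed hyperbolic 3-manifold, for every closed target. It also follows that the volume is, up to scale, the only invariant of closed hyperbolic 3-manifolds that satisfies this inequality and is multiplicative under coverings.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A finite-volume hyperbolic 3-manifold is remembered by its system of finite covers. Liu \cite{Liu23} showed that the profinite completion of its fundamental group leaves only finitely many possibilities for the manifold. Xu \cite{Xu25} used the mapping degree of a profinite isomorphism to prove that such isomorphisms are regular in the cusped case; see also \cite{Han26}. More recently, Xu \cite{Xu26} proved that lattices in $\mathrm{PSL}(2,\mathbb{C})$ are profinitely rigid among themselves.

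The mapping degree has a rigidity theorem of its own. By Gromov and Thurston \cite{Gro82,Thu79}, a map $f:M\to N$ between closed hyperbolic 3-manifolds satisfies
\begin{equation}\label{GT}
\vol(M)\ge |\deg(f)|\cdot\vol(N),
\end{equation}
with equality only if $f$ is homotopic to a covering. Thus the finite covers of two non-commensurable manifolds can never be matched exactly, either profinitely or through the mapping degree. This paper asks whether they can be matched approximately.

\begin{convention*}
Closed 3-manifolds are connected and oriented. In Sections \ref{sec:2}--\ref{sec:5}, complexes and their finite covers may be disconnected, but a finite cover has the same degree over every component of its base.
\end{convention*}

\subsection{Almost isometric maps}
In dimension two, the Ehrenpreis conjecture, proved by Kahn--Markovic \cite{KM15}, provides finite covers of any two closed hyperbolic surfaces that are $(1+\epsilon)$-bilipschitz. Mostow rigidity forbids the same statement in dimension three. Our main result shows that a version of it survives, if one allows maps of higher degree and an exceptional set of small relative volume.

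\begin{theorem}\label{main:isometric}
Suppose $M$ and $N$ are closed hyperbolic 3-manifolds and $\epsilon>0$. Then there exist a connected finite cover $M'$ of $M$ and a piecewise smooth map $f:M'\to N$ with the following properties.
\begin{enumerate}[leftmargin=*]
\item Outside a subset of volume at most $\epsilon\vol(M')$, the derivative of $f$ preserves orientation and is $(1+\epsilon)$-bilipschitz.
\item $\deg(f)\cdot\vol(N)\ge(1-\epsilon)\vol(M')$.
\end{enumerate}
\end{theorem}

So the equality case of \eqref{GT} is not stable under passing to finite covers: no definite proportion of the volume is lost between any two commensurability classes.

\subsection{The simplicial volume}
Let $\|N\|$ denote the simplicial volume of $N$. For hyperbolic $N$ it equals $\vol(N)/v_3$, where $v_3$ is the volume of the regular ideal tetrahedron.

Sun \cite{Sun15} proved that every closed hyperbolic 3-manifold $M$ has a finite cover mapping with non-zero degree to any given closed 3-manifold $N$. Liu--Sun \cite{LS18} obtained degree one. Combining Sun's theorem with work of Gaifullin \cite{Gai13}, Derbez--Liu--Sun--Wang \cite{DLSW17} found a constant $c(M)$ such that, for every $N$ and every $\epsilon>0$, some finite cover $M'$ has a map $f:M'\to N$ of non-zero degree with
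\begin{equation}\label{DLSW}
\|M'\|\le c(M)\cdot|\deg(f)|\cdot(\|N\|+\epsilon).
\end{equation}
We show that one can always take $c(M)=1$, which is the best possible value.

\begin{theorem}\label{main:simplicial}
Let $M$ be a closed hyperbolic 3-manifold. For every closed 3-manifold $N$,
$$
\|N\|=\inf\frac{\|M'\|}{\deg(f)},
$$
where $M'$ ranges over the connected finite covers of $M$ and $f:M'\to N$ over the maps of positive degree.
\end{theorem}

Numerical invariants that are multiplicative under coverings and obey the degree inequality go back to Milnor--Thurston \cite{MT77} and Gromov \cite{Gro82}. These two properties turn out to characterize the hyperbolic volume.

\begin{corollary}\label{main:unique}
Let $v$ assign a non-negative real number to each closed hyperbolic 3-manifold. Suppose $v(M)\ge|\deg(f)|\,v(N)$ for every map $f:M\to N$, with equality for coverings. Then there is a constant $c$ such that $v(N)=c\|N\|$ for all hyperbolic $N$. If $v$ is defined, with the same properties, on all closed 3-manifolds, then $v(N)\le c\|N\|$ for all $N$.
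\end{corollary}

\subsection{Approximation by virtual homomorphisms}
These results come from a general approximation theorem.

\begin{definition}\label{def:intro}
Let $\Gamma$ be a finitely generated group, and let $\Lambda$ be a countable group acting freely on a countable set $L$. Then $\Gamma$ acts by translation on the space $\Lambda\backslash L^\Gamma$ of maps $u:\Gamma\to L$ modulo $\Lambda$. For a finite set $B\subseteq\Gamma$, the {\em $B$-pattern} of $u$ is the $\Lambda$-orbit of $u|_B$.

An invariant probability measure on $\Lambda\backslash L^\Gamma$ is {\em bounded} if, for each $B$, only finitely many $B$-patterns have positive probability. It is {\em periodic} if it is finitely supported. A sequence of measures {\em converges} to $\mu$ if the probability of each pattern does.
\end{definition}

The class of $u$ has a finite orbit exactly when $u$ is equivariant for a homomorphism from a finite-index subgroup of $\Gamma$ to $\Lambda$. For $L=\Lambda$, invariant measures are the randomorphisms of Monod \cite{Mon06}. Every cocycle into $\Lambda$ over a probability measure preserving action of $\Gamma$ defines one.

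\begin{theorem}\label{main:approx}
Let $\Gamma$ be the fundamental group of a closed hyperbolic 3-manifold. For any $\Lambda$ and $L$, every bounded invariant probability measure on $\Lambda\backslash L^\Gamma$ is a limit of periodic ones.
\end{theorem}

For free groups this is elementary. To reduce to that case, we cut twice along quasi-convex subgroups, each time in a large cyclic cover, so that the cut is small compared with the volume. The difficulty is to glue back. The approximations on the two sides of a cut give different virtual homomorphisms on the edge group, which merely have nearly the same local statistics. The key step is Proposition \ref{prop:glue}: one fixed covering space, inserted at the cut, suffices to join {\em any} two virtual homomorphisms whose local statistics agree exactly. Virtual retractions then turn approximate agreement into exact agreement.

\begin{remark}
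The maps in Theorem \ref{main:isometric} have large degree. We do not prove that they can be replaced by degree-one maps onto finite covers of $N$, and we do not treat cusped $M$.
\end{remark}

\subsection*{Related works}
For free groups, the density of periodic measures and its use in perturbing subgroups into lattices are due to Bowen \cite{Bow03,Bow09}. Section \ref{sec:6} follows his idea. For trivial $\Lambda$, Theorem \ref{main:approx} amounts to property MD of Kechris \cite{Kec12}, which Bowen--Tucker-Drob \cite{BT13} proved for virtually fibered hyperbolic 3-manifold groups. Property MD was used in \cite{FLPS16} to find efficient integral cycles on finite covers. It does not produce homomorphisms, since it allows errors on a small set, whereas a homomorphism must respect every relation.

The nested marks in Section \ref{sec:4} are modelled on the nested equivalence relations in Agol's proof of the virtual Haken conjecture \cite{Ago13}, and on Gaifullin's commuting involutions \cite{Gai13}. Proposition \ref{prop:connector} is a simple instance of the trivial wall projections of Haglund--Wise \cite{HW12}.

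\subsection{Structure of the paper}
Section \ref{sec:2} collects facts about cube complexes. Section \ref{sec:3} restates the approximation problem in terms of labelled covers and treats free groups. Section \ref{sec:4} contains the gluing construction, and Section \ref{sec:5} deduces Theorem \ref{main:approx}. Theorem \ref{main:isometric} is proved in Section \ref{sec:6}. Theorem \ref{main:simplicial} and Corollary \ref{main:unique} are proved in Section \ref{sec:7}.

\section{Preliminaries on cube complexes}\label{sec:2}

\subsection{$W$-complexes}
Let $W$ be a right-angled Coxeter group with a finite set of standard generators. When we say that two generators commute, we mean that they are also distinct.

\begin{definition}\label{def:W}
A {\em $W$-complex} is a compact cube complex in which every edge is given a generator of $W$, called its {\em type}, so that the following hold.
\begin{enumerate}[leftmargin=*]
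\item Opposite edges of a square have the same type.
\item\label{W2} The edges at a vertex have distinct types. A set of them spans a cube if and only if their types pairwise commute, and this cube is unique.
\item Every closed edge path contains an even number of edges of each type.
\end{enumerate}
\end{definition}

A $W$-complex is non-positively curved, and its finite covers are $W$-complexes. A type-preserving map between $W$-complexes is a local isometry. Each hyperplane $\h$ has an embedded carrier $\h\times[0,1]$, and we call $\h\times(0,1)$ its {\em open carrier}.

\begin{theorem}[{\cite{Ago13,HW08}}]\label{thm:special}
A compact connected non-positively curved cube complex with word-hyperbolic fundamental group has a connected finite cover which is a $W$-complex for some $W$.
\end{theorem}

\begin{theorem}[{\cite{Hag08,SW15}}]\label{thm:core}
Let a word-hyperbolic group act properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex, and let $B$ be a quasi-convex subgroup. Then every compact subset lies in a $B$-invariant, $B$-cocompact convex subcomplex.
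\end{theorem}

We also use two standard facts about a convex subcomplex of a $\mathrm{CAT}(0)$ cube complex; see \cite{HW08,Hag08}. The union of all cubes meeting it is again convex, and the nearest-point projection of vertices onto it extends to a cubical retraction. Here a {\em cubical} map is allowed to collapse a cube onto a cube of smaller dimension.

\subsection{Completions}
The next lemma is the canonical completion of Scott \cite{Sco78} and Haglund--Wise \cite{HW08}. We recall it because we need the formula for the retraction.

\begin{lemma}\label{lem:completion}
Let $f:Y\to X$ be a type-preserving map of $W$-complexes. There exist a finite cover $X\ltimes Y\to X$, containing $Y$ as a subcomplex on which the projection is $f$, and a cubical retraction $r:X\ltimes Y\to Y$. An edge of type $s$ at a vertex $v$ is sent to the edge of type $s$ at $r(v)$ if there is one, and is collapsed otherwise.
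\end{lemma}
\begin{proof}
For a vertex $y$ of $Y$, let $y\cdot s$ be the other end of the edge of type $s$ at $y$ if this edge exists, and let $y\cdot s=y$ otherwise. Suppose $s$ and $t$ commute. If both types occur at $y$, the two edges span a square. If $s$ occurs at $y$ and $t$ does not, then $t$ does not occur at $y\cdot s$ either, by Definition \ref{def:W}\,(\ref{W2}). In all cases $y\cdot s\cdot t=y\cdot t\cdot s$, so $W$ acts on $Y^0$.

Let $X\ltimes Y$ be the cover with vertex set $X^0\times Y^0$ in which an edge of type $s$ from $x$ to $x'$ lifts to edges from $(x,y)$ to $(x',y\cdot s)$. Embed $Y$ by $y\mapsto(f(y),y)$, and put $r(x,y)=y$. By the previous paragraph, opposite edges of a square are either both collapsed or both preserved. Hence $r$ extends over all cubes.
\end{proof}

\begin{corollary}\label{cor:trivialize}
Let $C\to X$ be a type-preserving map of $W$-complexes, and let $C'\to C$ be a finite cover. There is a finite cover $\widehat X\to X$ such that $C'$ pulls back to a trivial cover of $\widehat X\times_XC$.
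\end{corollary}
\begin{proof}
Choose $\widehat X$ so that $X\ltimes C'$ pulls back to a trivial cover of $\widehat X$. The cover $C'$ is a union of components of the pull-back of $X\ltimes C'$ to $C$.
\end{proof}

\subsection{Cutting along hyperplanes}
A {\em cut system} in a $W$-complex $X$ is a family $\cut$ of pairwise disjoint co-oriented hyperplanes. For $\h\in\cut$, let $\Sigma_\h=\h\times\{1\}$ be the positive side of the carrier.

We form a complex $X|\cut$ as follows: for each $\h\in\cut$, remove the open carrier and attach a new copy of $\h\times[0,1]$ along $\h\times\{0\}$ only. The result contains two copies of $\Sigma_\h$. The original copy is denoted by $\partial^+_\h$, and the free end of the new collar by $\partial^-_\h$. Identifying these copies recovers $X$. It is immediate from Definition \ref{def:W} that $X|\cut$ is a $W$-complex, and the map $X|\cut\to X$ preserves types.

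\section{Labelled covers}\label{sec:3}

\subsection{Definitions}
Let $\Lambda$ act freely on $L$, and write $L=\Lambda\times A$. The elements of $A$ are called {\em colours}. All complexes in this section are cubical or simplicial.

\begin{definition}
A {\em labelling} of a complex assigns a colour to each vertex and an element of $\Lambda$ to each oriented edge. Reversing an edge inverts its element, and the product around each 2-cell is required to be $1$. The colours and group elements used are called {\em labels}. A {\em labelled cover} of $X$ is a finite cover of $X$ with a labelling.
\end{definition}

Labellings pull back under cubical maps, with collapsed edges labelled by $1$.

Let $X$ be compact and connected, let $G=\pi_1X$, and let $V$ be the vertex set of the universal cover $\widetilde X$. A map $u=(\lambda,a):V\to\Lambda\times A$ gives the vertex $v$ the colour $a(v)$ and the edge from $v$ to $w$ the label $\lambda(v)^{-1}\lambda(w)$. This identifies the labellings of $\widetilde X$ with $\Lambda\backslash L^V$. Patterns on finite subsets of $V$, and convergence of measures, are defined as in Definition \ref{def:intro}.

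A {\em random labelling} of $X$ is a $G$-invariant probability measure on $\Lambda\backslash L^V$. It is {\em bounded} if only finitely many labels occur with positive probability, which is equivalent to the condition in Definition \ref{def:intro}.

A labelled cover $X'$ defines a periodic random labelling: choose uniformly one of the $\deg(X'\to X)$ lifts $\widetilde X\to X'$ of the covering map, and pull back. In this way, labelled covers correspond to finite $G$-sets with an equivariant map to $\Lambda\backslash L^V$. Convergence of labelled covers means convergence of these measures.

\begin{definition}
The complex $X$ is {\em approximable} if, for all $\Lambda$ and $L$, every bounded random labelling is the limit of a sequence of labelled covers. It is {\em boundedly approximable} if the sequence can always be chosen to use finitely many labels in total.
\end{definition}

\subsection{Changing the complex}

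\begin{lemma}\label{lem:model}
Both properties depend only on $G=\pi_1X$. If a finite-index subgroup of $G$ has one of them, then so does $G$.
\end{lemma}
\begin{proof}
Let $V$ and $V'$ be free $G$-sets with orbit representatives $v_1,\dots,v_k$ and $w_1,\dots,w_l$. Let $\Lambda$ act diagonally on $L^k$. To $u:V\to L$ associate the map $\Phi u:V'\to L^k$ given by
$$
\Phi u(gw_j)=\bigl(u(gv_1),\dots,u(gv_k)\bigr).
$$
To any $u':V'\to L^k$ associate the map $\Psi u':V\to L$ whose value at $gv_i$ is the $i$-th coordinate of $u'(gw_1)$. Both operations commute with $G$ and $\Lambda$, and $\Psi\Phi$ is the identity. For both, the pattern of the output on a finite set is determined by the pattern of the input on some finite set. Hence they preserve boundedness, labelled covers, convergence, and the use of finitely many labels. To approximate $\mu$, we can therefore approximate $\Phi_*\mu$ and apply $\Psi$.

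Now let $X_1\to X$ be a connected finite cover. A random labelling $\mu$ of $X$ is also one of $X_1$, and a labelled cover of $X_1$ is also one of $X$. Its measure over $X$ is an average of finitely many $G$-translates of its measure over $X_1$. Since $\mu$ is $G$-invariant, convergence to $\mu$ over $X_1$ implies convergence over $X$.
\end{proof}

We may thus speak of (boundedly) approximable groups. The argument with $V=\Gamma$ shows that Theorem \ref{main:approx} follows once $\Gamma$ is known to be approximable.

\subsection{Free groups}
The following lemma is essentially due to Bowen \cite{Bow03,Bow09}.

\begin{lemma}\label{lem:free}
If $\pi_1X$ is free, then every bounded random labelling $\mu$ of $X$ is a limit of labelled covers that use only labels occurring in $\mu$.
\end{lemma}
\begin{proof}
By the proof of Lemma \ref{lem:model}, it suffices to prove the following when $X$ is a rose and $B$ is a ball of positive radius about $1$ in the Cayley tree: there are labelled covers whose distribution of $B$-patterns is arbitrarily close to that of $\mu$ and has the same support.

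For each free generator $s$, invariance says that the marginal of this distribution on $B\cap sB$ is the $s$-translate of its marginal on $s^{-1}B\cap B$. These are linear equations with rational coefficients. So we may perturb the distribution to a rational solution with the same support. Realize this solution by a finite set $\Omega$ with a $B$-pattern $P_\omega$ attached to each $\omega\in\Omega$.

By the equations, for each $s$ there is a permutation $\omega\mapsto\omega s$ of $\Omega$ such that $P_\omega$ agrees on $B\cap sB$ with the $s$-translate of $P_{\omega s}$. These permutations define a cover of the rose. Give the vertex $\omega$ the colour of $1$ in $P_\omega$. Give the edge from $\omega$ to $\omega s$ the label of the edge from $1$ to $s$ in $P_\omega$. There are no 2-cells, so this is a labelling. Induction along geodesics in $B$ shows that its $B$-pattern at $\omega$ is $P_\omega$.
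\end{proof}

\section{Gluing along hyperplanes}\label{sec:4}

We fix the following setting throughout this section.

\begin{convention}\label{conv:setting}
A {\em cyclic cutting setting} $(X,\cut)$ consists of the following.
\begin{enumerate}[leftmargin=*]
\item $X$ is a connected $W$-complex with word-hyperbolic fundamental group.
\item $\cut$ is a cut system in $X$, and $\sigma:\pi_1X\to\Z$ is the algebraic intersection number with $\cut$.
\item $X_n\to X$ is the $\Z/n$-cover defined by $\sigma$. The preimage of $\cut$ consists of $n$ disjoint copies of $\cut$. We choose one, and still denote it by $\cut$.
\item $Y_n=X_n|\cut$. Note that $\sigma$ vanishes on the fundamental group of each component of $Y_n$.
\end{enumerate}
\end{convention}

\subsection{Connectors}

\begin{proposition}\label{prop:connector}
For each $\h\in\cut$ there is a finite cover $X_\h\to X$, containing an isomorphic lift of $\h$, such that $K_\h=X_\h|\h$ has the following structure. There is a cubical map $\varrho:K_\h\to\Sigma_\h$ which is the identity on both $\partial^+_\h$ and $\partial^-_\h$. There is also a family of hyperplanes of $K_\h$, called the {\em fence}, whose carriers miss $\partial^\pm_\h$, such that the following hold.
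\begin{enumerate}[leftmargin=*]
\item\label{con1} For each fence hyperplane, $\varrho$ collapses the edges dual to it, and sends every loop in its carrier to a null-homotopic loop.
\item\label{con2} After the open carriers of the fence are removed, $\partial^+_\h$ and $\partial^-_\h$ lie in different components.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\widetilde\h$ be a hyperplane of $\widetilde X$ over $\h$, with stabilizer $P$ and carrier $\widetilde N$. Choose $\delta\ge1$ so that geodesic triangles in the 1-skeleton of $\widetilde X$ are $\delta$-thin. Taking cubical neighbourhoods repeatedly, we obtain a convex $P$-cocompact subcomplex $\widetilde H$ containing the $(2\delta+2)$-neighbourhood of $\widetilde N$. It lies in the $\rho$-neighbourhood of $\widetilde N$ for some $\rho$.

We first observe that if a hyperplane $\mathfrak a$ does not meet $\widetilde H$, then its carrier meets $\widetilde H$ in a bounded set. Otherwise the carrier, being convex, contains arbitrarily long geodesics with both ends within $\rho$ of $\widetilde N$. Since $\widetilde N$ is convex and quadrilaterals are $2\delta$-thin, the middle of such a geodesic comes within $2\delta$ of $\widetilde N$. Then an edge dual to $\mathfrak a$ lies in $\widetilde H$, a contradiction.

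The quotient $H=P\backslash\widetilde H$ is a $W$-complex with a type-preserving map to $X$. It contains a copy of the carrier of $\h$, and $\h$ separates $H$, because $P$ preserves the two sides of $\widetilde\h$. Let $X_\h=X\ltimes H$, with retraction $r:X_\h\to H$. Let $p:H\to\Sigma_\h$ be the cubical retraction induced by nearest-point projection. Then $p\circ r$ induces the map $\varrho$.

Let the fence consist of the hyperplanes of $X_\h$ dual to those edges which have an end in $H$ but are not contained in $H$. By Lemma \ref{lem:completion} these edges are collapsed by $r$, and hence so are all edges dual to the fence. Every edge of $X_\h$ at a vertex of the carrier of $\h$ lies in $H$, and is not collapsed by $r$. So the carriers of the fence miss the carrier of $\h$. No edge of $H$ is dual to the fence, while every edge leaving $H$ is. Thus $H$ is a component of the complement of the open carriers of the fence. Since $\h$ separates $H$, this proves (\ref{con2}).

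It remains to consider loops. Let a fence hyperplane be dual to an edge of type $s$ leaving $H$ at the vertex $y$. Choose a lift $\widetilde y\in\widetilde H$. The edge of type $s$ at $\widetilde y$ exists in $\widetilde X$ but not in $\widetilde H$. By convexity, its hyperplane $\mathfrak a$ does not meet $\widetilde H$.

A loop at $y$ in the carrier of the fence hyperplane is sent by $r$ to a loop $\gamma$ in $H$, all of whose edges have types commuting with $s$. By Definition \ref{def:W}\,(\ref{W2}), the lift of any power of $\gamma$ starting at $\widetilde y$ stays in the carrier of $\mathfrak a$. It therefore stays in a bounded set. Since $P$ is torsion-free and acts properly on $\widetilde H$, the loop $\gamma$ is null-homotopic. This proves (\ref{con1}).
\end{proof}

We call $K_\h$ a {\em connector}. The connectors are now fixed, and they do not depend on $n$. Let $X_n^\sharp$ be the complex obtained from $Y_n$ and the connectors by gluing, for each $\h\in\cut$, the subcomplex $\partial^\mp_\h$ of $Y_n$ to the subcomplex $\partial^\pm_\h$ of $K_\h$. It is a cover of $X$ of degree $n+n_0$, where $n_0=\sum_\h\deg(X_\h\to X)$.

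Number the fence hyperplanes of all the connectors as $A_1,\dots,A_k$. Choose a vertex $a_j$ in the carrier of $A_j$. Let $D\ge 1$ bound the diameters of the 1-skeleta of these carriers, and put
$$
t_j=(2k-2j+1)D+1\quad(1\le j\le k),\qquad R=2kD+1 .
$$

\subsection{Balanced covers}
For each vertex $a$ of $\Sigma_\h$, fix a lift $\widetilde a$ to the universal cover $\widetilde\Sigma_\h$. Let $\cS$ be a labelled cover of $\Sigma_\h$, and let $\xi$ be a vertex of $\cS$ over $a$. Pull the labelling back along $(\widetilde\Sigma_\h,\widetilde a)\to(\cS,\xi)$. The {\em $t$-pattern of $\xi$} is the resulting pattern on the ball of radius $t$ about $\widetilde a$.

\begin{definition}
Let $\Y$ be a labelled cover of $Y_n$. Its restrictions to $\partial_\h^\pm$ are two labelled covers $\cS_\h^\pm$ of $\Sigma_\h$. The {\em defect} $\defect(\Y)$ is the finitely supported integer vector, indexed by triples $(\h,a,\text{an $R$-pattern})$, whose entry is the number of vertices over $a$ with this pattern in $\cS^+_\h$ minus the corresponding number in $\cS^-_\h$. We call $\Y$ {\em balanced} if $\defect(\Y)=0$.
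\end{definition}

The defect is additive under disjoint unions. For a balanced cover, $\cS_\h^+$ and $\cS_\h^-$ need not be isomorphic, even as unlabelled covers.

\begin{proposition}\label{prop:glue}
Let $\Y$ be a balanced labelled cover of $Y_n$. Then there is a labelled cover of $X_n^\sharp$ whose part over $Y_n$ is a finite cover of $\Y$ with the pulled-back labelling. It uses only $1$ and the labels of $\Y$.
\end{proposition}
\begin{proof}
For $1\le j\le k+1$, let $Z_j\subseteq X_n^\sharp$ be the complement of the open carriers of $A_j,\dots,A_k$. Thus $Z_1$ contains all the vertices, and $Z_{k+1}=X_n^\sharp$. We construct the cover over $Z_1$, and then glue across the fence hyperplanes one at a time.

\medskip
\textbf{Step 1:} the cover over $Z_1$.

Define a labelled cover $\cZ_1$ of $Z_1$ as follows. Over $Y_n$ take $\Y$. Over the component of $K_\h\cap Z_1$ that is glued to the subcomplex $\partial_\h^-$ of $Y_n$, take the pull-back $\varrho^*\cS_\h^-$. Over all other components of $K_\h\cap Z_1$, take $\varrho^*\cS^+_\h$. These pieces fit together by Proposition \ref{prop:connector}\,(\ref{con2}), and they have the same degree.

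\medskip
\textbf{Step 2:} marks.

Let $v$ be a vertex in the carrier of $A_j\subseteq K_\h$. A vertex $\xi$ of $\cZ_1$ over $v$ is, by definition, a vertex of $\cS^+_\h$ or $\cS^-_\h$ over $\varrho(v)$. Join $v$ to $a_j$ by a path in the carrier, and lift the $\varrho$-image of this path starting at $\xi$. Define the {\em $j$-mark} of $\xi$ to be the $t_j$-pattern of the endpoint. By Proposition \ref{prop:connector}\,(\ref{con1}), it does not depend on the path. Marks have the following properties.

\begin{enumerate}[label=(\alph*),leftmargin=*]
\item\label{ma} Any given $j$-mark occurs the same number of times over every vertex of the carrier of $A_j$.

Indeed, path lifting is a bijection onto the fiber of $\cS_\h^+$ or $\cS_\h^-$ over $\varrho(a_j)$. The counts in these two fibers agree, because $\Y$ is balanced and $t_j\le R$.

\item\label{mb} Let $e$ be an edge of $A_j$ such that $e\times\{0\}$ and $e\times\{1\}$ lie in $Z_1$. The two ends of any lift of either edge to $\cZ_1$ have the same $j$-mark. If a lift of $e\times\{0\}$ and a lift of $e\times\{1\}$ have the same $j$-mark, then they have the same label.

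The first claim holds by construction. For the second, the two edges have the same image under $\varrho$, and $t_j\ge D+1$, so the label can be read off from the mark.

\item\label{mc} Let $i<j$, and let $v,v'$ be the ends of an edge that is dual to $A_i$ and lies in the carrier of $A_j$. If vertices of $\cZ_1$ over $v$ and $v'$ have the same $i$-mark, then they have the same $j$-mark.

To see this, join $a_i$ to $a_j$ through $v$ by a path of length at most $2D$ in the two carriers. Since $t_i\ge t_j+2D$, the $i$-mark of a vertex over $v$ determines its $j$-mark. The rule depends only on the homotopy class of the $\varrho$-image of this path. The class is the same for $v'$, because $\varrho$ collapses the edge from $v$ to $v'$.
\end{enumerate}

\medskip
\textbf{Step 3:} gluing.

We construct by induction on $j$ a finite cover $\widehat X_j\to X_n^\sharp$, and a labelled cover $\cZ_j$ of the preimage $\widehat Z_j\subseteq \widehat X_j$ of $Z_j$, satisfying two conditions.
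\begin{enumerate}[label=(\roman*),leftmargin=*]
\item Over the preimage of $Z_1$, it is the pull-back of $\cZ_1$. In particular, its vertices inherit marks.
\item\label{ind2} For $i<j$, each edge of $\cZ_j$ over an edge dual to $A_i$ has label $1$, and its ends have the same $i$-mark.
\end{enumerate}
These conditions persist when $\widehat X_j$ is replaced by a further finite cover. For $j=1$, take $\widehat X_1=X_n^\sharp$.

Suppose $\cZ_j$ has been constructed, with $j\le k$. The preimage of $Z_{j+1}$ in $\widehat X_j$ is obtained from $\widehat Z_j$ by attaching a product $C\times[0,1]$ along $C\times\{0,1\}$. Here $C$ is the preimage of $A_j\cap Z_{j+1}$. It is a $W$-complex, and $C\times\{0\}\to\widehat X_j$ preserves types.

The $j$-mark is constant along the edges of $\cZ_j$ over $C\times\{0\}$ and over $C\times\{1\}$. For edges coming from $Z_1$, this is \ref{mb}. Every other edge lies over an edge dual to some $A_i$ with $i<j$, and for it the claim follows from \ref{ind2} and \ref{mc}.

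For $c\in C$, consider the set of bijections from the fiber of $\cZ_j$ over $(c,0)$ to the fiber over $(c,1)$ that preserve $j$-marks. By the previous paragraph, these sets form a finite cover $C'\to C$. By \ref{ma} they are non-empty, and their cardinality is constant. By Corollary \ref{cor:trivialize}, after replacing $\widehat X_j$ by a finite cover $\widehat X_{j+1}$ we may assume that $C'\to C$ has a section.

A section is an isomorphism between the covers of $C\times\{0\}$ and $C\times\{1\}$. We use it to extend $\cZ_j$ over $C\times[0,1]$, and we give all new edges the label $1$. Each new square lies over $e\times[0,1]$ for an edge $e$ of $C$. Its two old edges have the same $j$-mark. They therefore have equal labels: by \ref{mb} if they come from $Z_1$, and by \ref{ind2} otherwise. So the product around the square is $1$, and we have obtained $\cZ_{j+1}$.

Finally, the composite $\cZ_{k+1}\to\widehat X_{k+1}\to X_n^\sharp$ is the required labelled cover.
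\end{proof}

\subsection{Removing a small defect}

\begin{lemma}\label{lem:reverse}
For every labelled cover $\Y$ of $Y_n$, there is a labelled cover $\Y^*$ of $Y_n$ with $\defect(\Y^*)=-\defect(\Y)$. It uses only $1$ and the labels of $\Y$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:completion} to $\Y\to Y_n\to X_n$, and pull the labelling of $\Y$ back to $X_n\ltimes\Y$ by the retraction. Now pull this labelled cover of $X_n$ back along $Y_n\to X_n$. The result is balanced, since its restrictions to $\partial^+_\h$ and $\partial^-_\h$ are the same labelled cover. It contains $\Y$, with its original labelling, as a union of components. Let $\Y^*$ be the union of the other components.
\end{proof}

\subsection{Conclusions}
A random labelling of $X$ pulls back to a random labelling of each component of $Y_n$, which we call its restriction.

\begin{proposition}\label{prop:step}
Let $(X,\cut)$ be a cyclic cutting setting, and let $\mu$ be a bounded random labelling of $X$. Suppose that for each $n$ there is a finite set of labels $E_n$ such that the restriction of $\mu$ to each component of $Y_n$ is a limit of labelled covers using only $E_n$. Then $\mu$ is a limit of labelled covers of $X$ using only $1$ and the labels in $\bigcup_nE_n$.
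\end{proposition}
\begin{proof}
Fix $n$. Taking several copies of the given covers to equalize their degrees, we obtain labelled covers $\Y_j$ of $Y_n$, of degree $d_j$, which converge to $\mu$ on each component. The subcomplexes $\partial_\h^+$ and $\partial_\h^-$ map to $X$ in the same way, and $\mu$ is invariant. So $R$-patterns have the same distribution on both under $\mu$. Therefore
$$
\defect(\Y_j)/d_j\longrightarrow0 .
$$

As $E_n$ is finite, the vectors $\defect(\Y_j)$ span a finite-dimensional rational vector space. Choose a basis $\defect(\Y_{j_1}),\dots,\defect(\Y_{j_q})$, and write
$$
\defect(\Y_j)/d_j=\sum_{i=1}^q c_{ij}\defect(\Y_{j_i}).
$$
The coefficients $c_{ij}$ are rational and tend to $0$ as $j\to\infty$. Let $m_j$ be a common denominator of $c_{1j},\dots,c_{qj}$. Take $m_j$ copies of $\Y_j$. For each $i$, add $m_jd_j|c_{ij}|$ copies of $\Y^*_{j_i}$ if $c_{ij}>0$, or of $\Y_{j_i}$ if $c_{ij}<0$. By Lemma \ref{lem:reverse}, the resulting cover $\Y_j'$ is balanced. The added part is a proportion $O(\sum_i|c_{ij}|)$ of the total degree, so $\Y'_j$ still converges to $\mu$ on each component.

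Proposition \ref{prop:glue} now gives labelled covers $\mathcal X_{n,j}\to X_n^\sharp\to X$. Their parts over $Y_n$ are finite covers of $\Y_j'$, and so have the same pattern distributions as $\Y'_j$.

Let $B\subseteq\widetilde X$ be a finite connected subcomplex. There are $n+n_0$ lifts $\widetilde X\to X_n^\sharp$. All but $C_B$ of them send $B$ into $Y_n$, away from the subcomplexes $\partial^\pm_\h$, where $C_B$ does not depend on $n$. Above each of these good lifts, the distribution of $B$-patterns in $\mathcal X_{n,j}$ converges to that of $\mu$ as $j\to\infty$. Hence the distribution of $B$-patterns of $\mathcal X_{n,j}$ differs from that of $\mu$, in total variation, by at most $C_B/(n+n_0)+o(1)$ as $j\to\infty$. A diagonal sequence with $n\to\infty$ therefore converges to $\mu$.
\end{proof}

\begin{corollary}\label{cor:step}
Let $(X,\cut)$ be a cyclic cutting setting.
\begin{enumerate}[leftmargin=*]
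\item\label{step1} If all components of all $Y_n$ have free fundamental groups, then $X$ is boundedly approximable.
\item\label{step2} If all components of all $Y_n$ are boundedly approximable, then $X$ is approximable.
\end{enumerate}
\end{corollary}
\begin{proof}
Part (\ref{step2}) is immediate from Proposition \ref{prop:step}. In part (\ref{step1}), Lemma \ref{lem:free} allows us to take every $E_n$ to be the finite set of labels occurring in $\mu$.
\end{proof}

\section{Approximation in hyperbolic 3-manifold groups}\label{sec:5}

Let $M$ be a closed hyperbolic 3-manifold. The group $\pi_1M$ acts properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex \cite{KM12,BW12}. By Agol \cite{Ago13}, some finite cover of $M$ fibers over the circle and contains a non-separating embedded quasi-Fuchsian surface. In view of Lemma \ref{lem:model}, we may assume that $M$ itself has both properties. Let $\Gamma=\pi_1M$, and let $\phi:\Gamma\to\Z$ be the fibered class. Its kernel $F$ is a closed surface group.

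\begin{lemma}\label{lem:realize}
Let $G\le\Gamma$ be a quasi-convex subgroup which is an HNN extension with base $B$, edge group $C$ and stable letter $t$, where $B$ and $C$ are quasi-convex in $\Gamma$. Let $\sigma:G\to\Z$ send $B$ to $0$ and $t$ to $1$. Then there is a cyclic cutting setting $(X,\cut)$ such that $\pi_1X$ has finite index in $G$ and the class of $\cut$ is the restriction of $\sigma$.
\end{lemma}
\begin{proof}
We may assume that $C$ and $tCt^{-1}$ lie in $B$. In the cube complex of $\Gamma$, Theorem \ref{thm:core} gives a convex $C$-cocompact subcomplex $\widetilde E$. It also gives a convex $B$-cocompact subcomplex $\widetilde V$ containing $\widetilde E$ and $t\widetilde E$. We obtain two local isometries from $E=C\backslash\widetilde E$ to $V=B\backslash\widetilde V$.

Use them to attach $E\times[0,1]$ to $V$. The result is a compact non-positively curved cube complex with fundamental group $G$, in which the hyperplane $E\times\{1/2\}$ is dual to $\sigma$. Let $X$ be the finite cover given by Theorem \ref{thm:special}, and let $\cut$ be the preimage of this hyperplane.
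\end{proof}

\begin{proposition}\label{prop:infinite}
Every quasi-convex subgroup $G$ of infinite index in $\Gamma$ is boundedly approximable.
\end{proposition}
\begin{proof}
The limit set of $G$ is a proper subset of the sphere at infinity, while the limit set of any finite-index subgroup of $F$ is the whole sphere. So $G\cap F$ has infinite index in $F$, and is therefore free. If $\phi(G)=0$, we are done by Lemma \ref{lem:free}.

Otherwise, let $\sigma:G\to\Z$ be the epimorphism of which $\phi|_G$ is a positive multiple. Since $G$ is finitely presented, a theorem of Bieri--Strebel \cite{BS78} expresses it as an HNN extension dual to $\sigma$, with finitely generated base and edge groups. These lie in $G\cap F$. By Scott--Swarup \cite{SS90}, finitely generated subgroups of infinite index in $F$ are quasi-convex in $\Gamma$.

Thus Lemma \ref{lem:realize} applies. In the resulting setting, the fundamental group of each component of $Y_n$ embeds in $\ker\sigma=G\cap F$, so it is free. The conclusion follows from Corollary \ref{cor:step}\,(\ref{step1}) and Lemma \ref{lem:model}.
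\end{proof}

\begin{proof}[Proof of Theorem \ref{main:approx}]
The non-separating quasi-Fuchsian surface expresses $\Gamma$ as an HNN extension with quasi-convex edge group, and hence with quasi-convex base. Let $(X,\cut)$ be the setting given by Lemma \ref{lem:realize}. Each component of $Y_n$ is compact and maps to $X$ by a local isometry, so its fundamental group is quasi-convex in $\Gamma$. This group lies in $\ker\sigma$, so it has infinite index. By Proposition \ref{prop:infinite}, it is boundedly approximable. By Corollary \ref{cor:step}\,(\ref{step2}) and Lemma \ref{lem:model}, $\Gamma$ is approximable.
\end{proof}

\section{Almost isometric maps}\label{sec:6}

We now apply Theorem \ref{main:approx} to the random labelling defined by a random isometry of $\HH^3$.

\begin{proof}[Proof of Theorem \ref{main:isometric}]
Write $M=\Gamma\backslash\HH^3$ and $N=\Lambda\backslash\HH^3$, where $\Gamma$ and $\Lambda$ are cocompact lattices in $\mathrm{PSL}(2,\mathbb{C})$. Fix a triangulation of $M$ by geodesic simplices, and let $V$ be the vertex set of its lift to $\HH^3$.

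Parametrize geodesic simplices by radial projection of affine simplices in the hyperboloid model. Then every map $u:V\to\HH^3$ extends to a map $\overline u:\HH^3\to\HH^3$ which is straight on each simplex, and this extension is natural under isometries.

Let $\eta>0$. There are finitely many $\Gamma$-orbits of simplices, so some $\delta>0$ has the following property. If $g\in\mathrm{PSL}(2,\mathbb{C})$ satisfies $d(u(v),gv)\le\delta$ at the four vertices of a tetrahedron, then the derivative of $\overline u$ on this tetrahedron preserves orientation and is $(1+\eta)$-bilipschitz. We call a tetrahedron {\em good} for $u$ if such a $g$ exists.

Choose a $\Lambda$-invariant subset $L\subseteq\HH^3$ with finitely many orbits, together with a $\Lambda$-equivariant Borel map $q:\HH^3\to L$ moving points by at most $\delta$. For $g\in\mathrm{PSL}(2,\mathbb{C})$, define
$$
u_g:V\to L,\qquad u_g(v)=q(gv).
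$$
The class of $u_g$ in $\Lambda\backslash L^V$ depends only on the coset $\Lambda g$. Let $\mu$ be the image of the invariant probability measure on $\Lambda\backslash\mathrm{PSL}(2,\mathbb{C})$ under $\Lambda g\mapsto u_g$. It is $\Gamma$-invariant. It is bounded, because $L$ is locally finite with finitely many orbits and $u_g$ increases distances by at most $2\delta$.

Every tetrahedron is good for every $u_g$, and goodness depends only on the pattern on the four vertices. Since $\Gamma$ is approximable, there is a labelled cover of $M$ in which the proportion of bad tetrahedra is at most $\eta$. Some component $M'$ has the same property. The labelling of $M'$ is given by a map $u:V\to L$ that is equivariant for a homomorphism $\pi_1M'\to\Lambda$. Hence $\overline u$ descends to a map $f:M'\to N$.

Let $C$ depend only on the triangulation of $M$ and be large enough. The bad tetrahedra then number at most $C\eta\vol(M')$, and their total volume is at most $C\eta\vol(M')$. The signed volume of a straight tetrahedron is at least $-v_3$. Integrating the pull-back of the volume form of $N$, we get
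$$
\deg(f)\cdot\vol(N)\ \ge\ \Bigl((1+\eta)^{-3}(1-C\eta)-v_3C\eta\Bigr)\vol(M').
$$
For $\eta$ small enough, both assertions follow.
\end{proof}

\begin{remark}
Let $N$ be a closed hyperbolic manifold of dimension $n>3$. The same proof, applied to $\HH^3\subseteq\HH^n$, gives a finite cover $M'$ and a map $M'\to N$ whose derivative is a $(1+\epsilon)$-bilipschitz embedding outside a subset of volume at most $\epsilon\vol(M')$.
\end{remark}

\section{Application to the simplicial volume}\label{sec:7}

To pass from hyperbolic targets to arbitrary ones, we use the following lemma.

\begin{lemma}\label{lem:hyperbolize}
For every closed 3-manifold $N$ and every $\epsilon>0$, there exist a closed hyperbolic 3-manifold $Q$ and a map $f:Q\to N$ of positive degree with $\|Q\|\le\deg(f)\cdot(\|N\|+\epsilon)$.
\end{lemma}
\begin{proof}
Let $N=N_1\#\cdots\#N_p$ be a prime decomposition, with $p=1$ if $N=S^3$. Then $\|N\|=\sum_i\|N_i\|$ by \cite{Gro82}. Fix $\eta>0$.

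\medskip
\textbf{Step 1:} surface bundles.

For each $i$ there is a surface bundle $Q_i$, with fiber $F_i$ of genus at least two, and a map $Q_i\to N_i$ of degree $d_i>0$, such that $\|Q_i\|\le d_i(\|N_i\|+\eta)$. If $\|N_i\|>0$, take a fibered finite cover of $N_i$, which exists by \cite{Ago13,PW18}. If $\|N_i\|=0$, apply \eqref{DLSW} and pass to a fibered finite cover of the source. Replacing the $Q_i$ by cyclic covers, we may assume that all $d_i$ equal the same number $d$.

Let $Q_i^{(m)}$ be the $m$-fold cyclic cover of $Q_i$. Choose $r$ at least as large as the rank of each $\pi_1N_i$. Collapsing $r$ extra summands $S^1\times S^2$ to circles, we obtain $\pi_1$-surjective maps of degree $md$ from $Q_i^{(m)}\#\,r(S^1\times S^2)$ to $N_i$. By \cite{RW92}, $\pi_1$-surjective maps of the same degree combine to a map of that degree between the connected sums. Thus
$$
P_m=Q_1^{(m)}\#\cdots\#\,Q_p^{(m)}\#\,pr(S^1\times S^2)
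$$
maps to $N$ with degree $md$.

\medskip
\textbf{Step 2:} a hyperbolic knot.

The manifold $P_m$ is obtained by gluing the products $F_i\times[0,m]$ to the boundary of
$$
Z=(F_1\times I)\#\cdots\#(F_p\times I)\#\,pr(S^1\times S^2),
$$
which does not depend on $m$. By Myers \cite{Mye93}, $Z$ contains a knot whose exterior $U$ is irreducible, boundary-irreducible, atoroidal and anannular.

The exterior $E_m$ of this knot in $P_m$ is obtained from $U$ by identifying the boundary components of genus at least two in pairs. It is irreducible. An essential torus in $E_m$ would give an essential torus or annulus in $U$, so $E_m$ is atoroidal. It has non-empty boundary and contains a closed incompressible surface of genus at least two, so it is not Seifert fibered. By Thurston's hyperbolization theorem, the interior of $E_m$ is hyperbolic of finite volume.

\medskip
\textbf{Step 3:} the volume of the exterior.

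Let $c_i$ be a real fundamental cycle of $Q_i$ with $|c_i|_1\le d(\|N_i\|+2\eta)$. Lift each of its simplices to the infinite cyclic cover $F_i\times\R$, obtaining a finite chain $\widetilde c_i$. Let $t$ be the generating deck transformation. Then $\partial\widetilde c_i=(t-1)z_i$ for a 2-cycle $z_i$ representing the fiber. Write $z_i=z_i^0+\partial w_i$, where $z_i^0$ is a fundamental cycle of $F_i\times\{0\}$. The chain
$$
(1+t+\cdots+t^{m-1})\,\widetilde c_i-(t^m-1)w_i
$$
has boundary $(t^m-1)z_i^0$. Retracting it into $F_i\times[0,m]$ gives a relative fundamental cycle of norm at most $m|c_i|_1+2|w_i|_1$.

Choose, once and for all, a relative fundamental cycle of $U$ whose boundary on the copies of $F_i$ consists of the cycles $\pm z_i^0$. Adding these chains gives
$$
\vol(E_m)/v_3=\|E_m,\partial E_m\|\le md\,(\|N\|+2p\eta)+C,
$$
where $C$ does not depend on $m$.

\medskip
\textbf{Step 4:} a branched cover.

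By Thurston's hyperbolic Dehn filling theorem \cite{Thu79}, the orbifold with underlying space $P_m$ and a sufficiently small cone angle $2\pi/k$ along the knot is hyperbolic, of volume less than $\vol(E_m)$. By Selberg's lemma it is covered by a manifold $Q$, say with degree $e$. The composite $f:Q\to P_m\to N$ has degree $emd$, and
$$
\frac{\|Q\|}{\deg(f)}\le\|N\|+2p\eta+\frac{C}{md}.
$$
Take $\eta$ small, and then $m$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:simplicial}]
The infimum is at least $\|N\|$, by the degree inequality for the simplicial volume. Conversely, let $0<\epsilon<1$, and take $f_2:Q\to N$ from Lemma \ref{lem:hyperbolize}. Theorem \ref{main:isometric} gives a connected finite cover $M'$ of $M$ and a map $f_1:M'\to Q$ with $(1-\epsilon)\|M'\|\le\deg(f_1)\|Q\|$. Therefore
$$
\frac{\|M'\|}{\deg(f_2\circ f_1)}\le\frac{\|N\|+\epsilon}{1-\epsilon}.
$$
Let $\epsilon\to0$.
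\end{proof}

\begin{proof}[Proof of Corollary \ref{main:unique}]
Let $M$ be hyperbolic, and let $N$ be any manifold on which $v$ is defined. For a connected finite cover $M'$ of $M$ and a map $f:M'\to N$ of positive degree,
$$
v(N)\le\frac{v(M')}{\deg(f)}=\frac{v(M)}{\|M\|}\cdot\frac{\|M'\|}{\deg(f)} .
$$
By Theorem \ref{main:simplicial}, $v(N)\le c\|N\|$ with $c=v(M)/\|M\|$. When $N$ is hyperbolic, exchanging the roles of $M$ and $N$ gives equality.
\end{proof}

\end{document}
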